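\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up just beyond the Moser growth]{Blow-up just beyond the Moser growth for scalar defocusing waves in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exponent $2$ in the Moser type inequalities of the plane is the threshold for global regularity in the class of real scalar defocusing wave equations. Namely, we construct a smooth odd function $f$, with $sf(s)>0$ for $s\neq0$ and $|f(s)|\leq C_\gamma e^{|s|^\gamma}$ for every $\gamma>2$, such that $u_{tt}-\Delta u+f(u)=0$ has solutions in $\mathbb R^{1+2}$ which start from smooth compactly supported data of arbitrarily small energy and blow up in finite time. This cannot happen when $\gamma=2$. The singularity is an infinite cascade of concentrating Moser functions of alternating sign.
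\end{abstract}
\maketitle

\section{Introduction}

For a bounded domain $\Omega\subset\R^2$, Moser's theorem \cite{M} gives
\begin{equation}\label{Mi}
\int_\Omega e^{4\pi u^2}\,dx\leq C|\Omega|,\qquad u\in H^1_0(\Omega),\quad\|\nabla u\|_2\leq1.
\end{equation}
In the whole plane, \eqref{Mi} has a subcritical counterpart due to Adachi and Tanaka \cite{AT} and a critical one due to Ruf \cite{R}. Cassani, Sani and Tarsi \cite{CST} proved that the two are equivalent once the constant in the former is improved, so that the number $4\pi$ matters less than one might think. They also showed that in the zero mass case, where only the Dirichlet norm is available, one still has
\begin{equation}\label{ZM}
u^*(t)-u^*(T)\leq\frac{\|\nabla u\|_2}{\sqrt{4\pi}}\sqrt{\log\frac Tt},\qquad 0<t\leq T,
\end{equation}
with Moser's truncated logarithms as extremals; here $u^*$ is the decreasing rearrangement. What all these results share is the exponent $2$ in $e^{u^2}$, or equivalently the square root in \eqref{ZM}.

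A main motivation for such inequalities, recalled in \cite{CST}, is the Cauchy problem for wave and Klein--Gordon equations
\begin{equation}\label{NLW}
u_{tt}-\Delta u+f(u)=0\quad\text{in }\R\times\R^2,\qquad (u,u_t)|_{t=0}=(u_0,u_1).
\end{equation}
Here $u$ is real valued and $f\in C^\infty(\R)$ is \emph{defocusing}, that is
\begin{equation}\label{sign}
sf(s)\geq0\quad\text{for all }s\in\R.
\end{equation}
With $F(s)=\int_0^sf\geq0$, the energy
$$
E=\int_{\R^2}\Big(\frac12u_t^2+\frac12|\nabla u|^2+F(u)\Big)dx
$$
is conserved, and global weak solutions exist whatever the growth of $f$, see \cite{Str}. The growth $e^{u^2}$ is called critical because it is the largest one controlled by the Dirichlet norm. At this growth, global well-posedness was obtained by Nakamura and Ozawa \cite{NO} for small data. For the model $f(s)=se^{s^2}$ it was extended by Ibrahim, Majdoub and Masmoudi \cite{IMM} up to the energy dictated by the constant $4\pi$. Then Struwe \cite{S1,S2} proved global regularity for smooth data of any size, so that here too the constant is not a threshold. See \cite{IMMN,SS} for scattering.

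\noindent This leaves the question whether the exponent $2$ is a threshold for the equation or only for the proofs. For faster growth, \eqref{NLW} is ill-posed in the energy space \cite{IMM2}, but this does not decide whether a smooth solution can become singular. The problem is recorded as open by Majdoub and Masmoudi \cite[Remark 2.4]{MM}.

\noindent In higher dimension, defocusing blow-up has been found by Tao \cite{T} for systems in $\R^3$ with $40$ components and a designed potential, and by Shao, Wei and Zhang \cite{SWZ1} for complex valued solutions. Very recently it has been obtained for real valued solutions, by Cadiot, Ionescu and Palasek \cite{CIP} and by Shao, Wei and Zhang \cite{SWZ2}. These works concern nonlinearities of power growth, all of which are subcritical in the plane. To our knowledge, no singular solution of \eqref{NLW}--\eqref{sign} with smooth data was known, for any growth of $f$. Our main result is the following

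\begin{thm}\label{main}
There exists an odd function $f\in C^\infty(\R)$ such that
\begin{equation}\label{growth}
sf(s)>0\ \text{ for }s\neq0,\qquad \sup_{s\in\R}|f(s)|e^{-|s|^\gamma}<\infty\ \text{ for every }\gamma>2,
\end{equation}
and with the following property. For every $\varepsilon>0$ there are radial data $u_0,u_1\in C_c^\infty(\R^2)$ with $E<\varepsilon$, and a time $t_*\in(0,\varepsilon)$, such that the solution of \eqref{NLW} is smooth in $[0,t_*)\times\R^2$ and
$$
\limsup_{t\uparrow t_*}u(t,0)=+\infty,\qquad\liminf_{t\uparrow t_*}u(t,0)=-\infty.
$$

\noindent Moreover, on any given bounded interval, $f$ can be taken equal to any prescribed smooth odd function satisfying the sign condition in \eqref{growth}.
\end{thm}

\noindent In particular, both the case of positive mass, $f'(0)>0$, and the zero mass case, $f'(0)=0$, are covered. Together with \eqref{Mi}, this determines the critical exponent.

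\begin{thm}\label{crit}
For $\gamma>0$, let $\mathcal F_\gamma$ be the class of smooth functions $f$ which satisfy \eqref{sign} and $|f(s)|\leq Ce^{C|s|^\gamma}$ for some $C$. The following are equivalent:
\begin{itemize}
\item[i)] for every $f\in\mathcal F_\gamma$, all data in $C_c^\infty(\R^2)$ of sufficiently small energy give rise to global smooth solutions of \eqref{NLW};
\item[ii)] $\gamma\leq2$.
\end{itemize}
If $\gamma<2$, no restriction on the energy is needed.
\end{thm}

\noindent The positive part of Theorem \ref{crit} is well known; what is new is that i) fails for every $\gamma>2$.

Let us describe the mechanism. The potential $F$ is close to an increasing staircase. When $u$ falls down a steep step along a spacelike surface, the square of its normal derivative increases by twice the height of the step. A level set of a smooth solution may stay extremely close to a light cone for a long time. In that case the energy released by the step is packed into a very thin converging shell, whose shape we can prescribe through the shape of the level set. We make the shell focus into a Moser function. This carries $u$ from the level $c_n$ to the level $-c_{n+1}$ at a cost in energy of the least order allowed by \eqref{ZM}. At the bottom of the Moser function we place a small copy of the initial configuration, which meets the next step, and so on.

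\noindent Several ingredients come from elsewhere. The idea of designing the potential is taken from \cite{T}, although the construction there relies on the Nash embedding theorem and needs many components. A configuration which reproduces itself at smaller scales drives the blow-up in \cite{T2}. The jump condition at a step is a hyperbolic version of the free boundary condition in \cite{BCN}, see also \cite{KO}. Our bookkeeping of small parameters is in the spirit of \cite{Co}, and we solve the equation away from the singular time and conclude by compactness as in \cite{Me}.

\section{A defocusing nonlinearity with steep steps}\label{SecSteps}

We reverse time, and look for a solution in the cone $\{|x|\leq t,\ 0<t\leq t_*\}$ which is smooth up to the lateral boundary and unbounded as $t\to0$. In Sections \ref{SecSteps}--\ref{SecCascade} all functions of $(t,x)$ are radial in $x$. We write $B_R$ for the closed disc of radius $R$ about the origin, and
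$$
\Box=\partial_t^2-\Delta,\qquad r=|x|,\qquad a=t-r,\qquad b=t+r,
$$
$$
|du|^2=u_t^2-|\nabla u|^2=4u_au_b.
$$
Positive constants $c,C$ are independent of the index $n$ below. We fix a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$.

\subsection{Small parameters}
Let $\mu\in(0,1)$ be an absolute constant, to be fixed in Section \ref{SecFocus}, and set
$$
\lambda_n=e^{-(2n-1)!},\qquad\delta_n=e^{-(2n)!},\qquad\eta_n=e^{-(2n+1)!},
$$
$$
\ell_1=1,\qquad\ell_{n+1}=\lambda_n\delta_n\ell_n,\qquad c_n=\mu^nn!.
$$
The index $n$ is always large, and we often omit it. With
$$
L=\log\frac1\eta,\qquad M=n!,\qquad D=\frac{c_n+c_{n+1}}{\mu^n},
$$
Stirling's formula gives, as $n\to\infty$,
\begin{equation}\label{par}
\frac DM\to\infty,\qquad\frac{D^2}{\log(1/\lambda)}\to0,\qquad\frac{c_n^2}{\log(1/\ell_n)}\to0,\qquad L=c_n^{2+o(1)}.
\end{equation}

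Let $\epsilon$ stand for $\delta$ or $\eta$. A sequence $v=(v_n)$ of smooth functions belongs to $S^m_\epsilon$ if
$$
\|v_n\|_{C^k}\leq\epsilon_n^{\,m-o(1)}\quad\text{as }n\to\infty,\text{ for every fixed }k,
$$
and $S^\infty_\epsilon=\bigcap_mS^m_\epsilon$. For functions on $\R^{1+2}$, this is required on every fixed bounded set. We call $v$ \emph{moderate} if $\|v_n\|_{C^k}\leq\delta_n^{-C_k}$ for every $k$, and \emph{negligible} if $v\in S^\infty_\delta$. Note that powers of $\lambda$ belong to $S^0_\delta$, moderate sequences belong to $S^0_\eta$, and elements of $S^1_\eta$ are negligible.

An operation on smooth functions is called \emph{tame} if for every $k$ there are $k',C$ with the following property. Suppose that the inputs, and the reciprocals of the quantities which the operation requires to be nonzero, have $C^{k'}$ norm at most $K\geq2$. Then the output has $C^k$ norm at most $K^C$, and a change of the inputs of $C^{k'}$ size $\rho\leq K^{-C}$ changes the output by at most $K^C\rho$ in $C^k$. By the chain rule, algebraic operations, square roots, derivatives, integrals, compositions, and inverse or implicit functions are tame. A tame operation preserves $S^0_\epsilon$, and turns perturbations in $S^m_\epsilon$, $m>0$, into perturbations in $S^m_\epsilon$. Likewise, it preserves moderate sequences and their negligible perturbations.

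\begin{lem}\label{iter}
Let $v^0\in S^0_\epsilon$ and let $\cN:v^0+S^1_\epsilon\to S^0_\epsilon$ act on each term of a sequence separately. Assume that $v-v'\in S^m_\epsilon$, $m\geq1$, implies $\cN(v)-\cN(v')\in S^m_\epsilon$. Then there is $v\in v^0+S^1_\epsilon$ such that $v-v^0-\epsilon\cN(v)\in S^\infty_\epsilon$, and $v$ is unique modulo $S^\infty_\epsilon$.
\end{lem}

\begin{proof}
Set $v^{j+1}=v^0+\epsilon\cN(v^j)$, so that $v^{j+1}-v^j\in S^{j+1}_\epsilon$. Let $j(n)\to\infty$ so slowly that $\|v_n^{i+1}-v_n^i\|_{C^i}\leq\epsilon_n^i$ for all $i<j(n)$, and put $v_n=v_n^{j(n)}$. Then $v-v^j\in S_\epsilon^{j+1}$ for every $j$, whence
$$
v-v^0-\epsilon\cN(v)=v-v^{j+1}+\epsilon\big(\cN(v^j)-\cN(v)\big)\in S_\epsilon^{j+2}.
$$
If the difference of two solutions lies in $S^m_\epsilon$, the equation places it in $S^{m+1}_\epsilon$. This gives uniqueness.
\end{proof}

\subsection{The function $f$}
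Let $G=\zeta^L$ and
$$
g_n(U)=-\frac1{2\eta}G'\Big(\frac U\eta\Big)+2\zeta(U)\Big(1-\zeta\Big(\frac U\eta\Big)\Big).
$$
Thus $g_n\geq0$ is supported in $[0,1]$ and equals $2$ on $[\eta,\frac12]$. Its primitive has a step of height about $\frac12$ on $[0,\eta]$.

Let $f_0$ be smooth and odd, with $sf_0(s)>0$ for $s\neq0$, and such that $f_0$ and each of its derivatives are $O(e^{-|s|^3})$. We may prescribe $f_0$ on a bounded interval. Choose $n_0$ so that this interval lies in $(-c_{n_0},c_{n_0})$ and $c_{n+1}\geq c_n+1$ for $n\geq n_0$. Define
\begin{equation}\label{deff}
f(s)=f_0(s)+\sum_{n\geq n_0}\frac{\mu^n}{\ell_n^2}\Big[g_n\Big(\frac{s-c_n}{\mu^n}\Big)-g_n\Big(\frac{-s-c_n}{\mu^n}\Big)\Big].
\end{equation}
The $n$-th term is supported in $c_n\leq|s|\leq c_n+\mu^n$ and, for large $n$, it is bounded by $\eta^{-2}=e^{2L}$. By \eqref{par}, $f$ satisfies \eqref{growth}.

Let $f^{\leq n}$ be obtained from \eqref{deff} by dropping the terms of index larger than $n$, and put $f_n(U)=\mu^{-n}\ell_n^2f^{\leq n}(c_n+\mu^nU)$. As long as $-D<U<1$, the function
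\begin{equation}\label{scale}
u(t,x)=(-1)^n\big(c_n+\mu^nU(t/\ell_n,x/\ell_n)\big)
\end{equation}
solves $\Box u+f(u)=0$ if and only if $\Box U+f_n(U)=0$. Since $\eta_{n-1}=\lambda_n$ and $c_n^3/L\to\infty$, we can write
\begin{equation}\label{split}
f_n(U)=g_n(U)-g_n(-2M-U)+\tilde g_n(U)+e_n(U).
\end{equation}
Here $\tilde g_n\in S^0_\delta$ is supported in $|U+M|\leq M/2$ and contains the earlier steps, whereas $e_n\in S^\infty_\eta$ comes from the tail of $f_0$.

\subsection{Radial waves}
By a \emph{free wave} we mean a smooth radial solution of $\Box u=0$ in $\R^{1+2}$. It is determined by its values $h(t)=u(t,0)$ on the axis, through the classical formula
\begin{equation}\label{mean}
u(t,x)=\cM h(t,x):=\frac1\pi\int_0^\pi h(t+r\cos\vartheta)\,d\vartheta,
\end{equation}
which is an average of $h$ over $[a,b]$. Differentiating, we find that $u_a$ and $u_b$ are given respectively by
\begin{equation}\label{meander}
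\frac1{\pi(b-a)}\int_a^bh'(s)\Big(\frac{b-s}{s-a}\Big)^{\pm1/2}ds.
\end{equation}
We also use the Abel transform of functions vanishing near $+\infty$,
\begin{equation}\label{abel}
\cI h(s)=\int_s^\infty\frac{h(y)}{\sqrt{y-s}}\,dy,\qquad\cI\cI h'=-\pi h.
\end{equation}

An \emph{interface} is a graph $\Sigma=\{t=\Theta(x)\}$ over a closed disc, with $\Theta$ smooth and radial and $|\nabla\Theta|<1$. We write $\varrho=(1-|\nabla\Theta|^2)^{1/2}$. Cauchy data on $\Sigma$ which vanish near the rim determine a free wave: extend $\Sigma$ to an entire spacelike graph and the data by zero. This operation is tame, $1/\varrho$ being counted among the inputs. Indeed, all derivatives of the solution on $\Sigma$ are computed from the equation by dividing only by powers of $\varrho$. It then suffices to apply the energy identity to the derivatives of a solution, or of the difference of two solutions.

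We denote by $\cP(\Sigma,q)$ the free wave which vanishes on $\Sigma$ and has derivative $q$ along the future unit normal. Poisson's formula reads
\begin{equation}\label{poisson}
\cP(\Sigma,q)(t,x)=\frac1{2\pi}\int_{\Sigma\cap\{|x-x'|<|t-t'|\}}\frac{\operatorname{sgn}(t-t')\,q(t',x')}{\sqrt{(t-t')^2-|x-x'|^2}}\,dS,
\end{equation}
where the normal and the area element $dS$ refer to the Minkowski metric.

Finally, let $W_0\in S^0_\delta$ be a free wave and let $g\in S_\delta^0$ on $\R$. If $W$ has the Cauchy data of $W_0$ at some time in $[0,1]$, then
\begin{equation}\label{weak}
\Box W+\delta^2g(W)=0\quad\Longrightarrow\quad W-W_0\in S^2_\delta.
\end{equation}
This follows by induction on $j$ from the energy inequality in cones, which bounds $W-W_0$ in $H^{j+1}$ by $C\delta^2\sup_t\|g(W)\|_{H^j}$.

\subsection{Crossing a step}
The next lemma says that $|du|^2$ jumps by $1$ across the step of $g_n$.

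\begin{lem}\label{layer}
Let $u^-\in S^0_\eta$ vanish on an interface $\{t=\Theta_0\}$ over a disc $B$, and be defined for $|t-\Theta_0|\leq\sqrt\eta$. Assume that one of the following holds:
\begin{itemize}
\item[(up)] $\Box u^-=0$, and $u^-_t>0$, $|du^-|^2=Q_0+1$ on the interface;
\item[(down)] $\Box u^-=-2$, and $u_t^-<0$, $|du^-|^2=Q_0$ on the interface.
\end{itemize}
Assume also that $Q_0>0$ and $\Theta_0,1/\varrho,1/Q_0\in S^0_\eta$. Then there are $\Theta_1\in\Theta_0+S^1_\eta$ and $Q_1\in Q_0+S^1_\eta$ with the following property. Suppose that, over a concentric disc $B'\subset B$, a function $u^+\in S^0_\eta$ satisfies respectively
\begin{itemize}
\item[(up)] $\Box u^+=-2$, and $u^+=\eta$, $u^+_t>0$, $|du^+|^2=Q_1$ on $\{t=\Theta_1\}$;
\item[(down)] $\Box u^+=0$, and $u^+=0$, $u^+_t<0$, $|du^+|^2=Q_1+1$ on $\{t=\Theta_1\}$.
\end{itemize}
Consider the layer over $B'$ bounded from above by $\{t=\Theta_1\}$, and from below by $\{u^-=0\}$ in the first case and $\{u^-=\eta\}$ in the second. Then there is a smooth function $U$, equal to $u^-$ below the layer and to $u^+$ above it, such that in the layer
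\begin{equation}\label{inlayer}
\begin{gathered}
0\leq U\leq\eta,\qquad|dU|^2\geq G(U/\eta)+\eta,\\
\|U\|_{C^k}\leq\eta^{-C_k},\qquad\Box U+g_n(U)\in S^\infty_\eta.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
We describe a function $U$ with timelike gradient through its level sets, $U(\Theta(s,x),x)=\eta s$. Regard $q=|dU|$ as a function of $(s,x)$, and let $\pm$ be the sign of $U_t$. Then $(U_t,-\nabla U)=\pm q(1,\nabla\Theta)/\varrho$, and the chain rule gives
$$
\Box U=\frac{(q^2)_s}{2\eta}\pm\dv\frac{q\nabla\Theta}{\varrho},
$$
where the divergence is taken at fixed $s$. Hence, writing $q=\sqrt{Q+G(s)}$, the equation $\Box U+g_n(U)=0$ for $0\leq s\leq1$ is equivalent to
\begin{equation}\label{hodo}
\Theta_s=\pm\eta\,\frac\varrho q,\qquad Q_s=-2\eta\Big(\pm\dv\frac{q\nabla\Theta}\varrho+2\big(1-\zeta(s)\big)\Big).
\end{equation}
Since $G\in S^0_\eta$, the right hand sides are $\eta$ times tame expressions in $(\Theta,Q)$.

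Let $(s^-,s^+)=(0,1)$ in case (up) and $(s^-,s^+)=(1,0)$ in case (down). Let $I^\pm$ be the one of the intervals $[0,\frac12]$, $[\frac34,1]$ which contains $s^\pm$. On these two intervals, \eqref{hodo} stands for $\Box U=0$ and $\Box U=-2$ respectively. Therefore the level sets of $u^-$ give an exact solution of \eqref{hodo} on $I^-\times B$, lying in $(\Theta_0,Q_0)+S^1_\eta$.

Write \eqref{hodo} as an integral equation, with the same initial value at $s^-$ as this solution. Lemma \ref{iter} yields a pair $(\Theta,Q)\in(\Theta_0,Q_0)+S^1_\eta$ on $[0,1]\times B$ which solves it modulo $S^\infty_\eta$. Let $(\Theta_1,Q_1)$ be its value at $s^+$. By the uniqueness in Lemma \ref{iter}, on $I^\pm\times B'$ the pair agrees modulo $S_\eta^\infty$ with the one given by the level sets of $u^\pm$. Using cutoffs in $s$, we change it by an element of $S^\infty_\eta$ so that the agreement is exact near $s^\pm$.

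The function $U$ defined by the resulting $\Theta$ joins $u^-$ and $u^+$ smoothly, and $|dU|^2=Q+G$ modulo $S^\infty_\eta$. Going back to the variables $(t,x)$ costs only a fixed power of $\eta$ for each derivative, so that \eqref{inlayer} follows.
\end{proof}

\section{Focusing onto a Moser profile}\label{SecFocus}

\subsection{Waves with a prescribed level set}
We start from $\phi^0=(t-2)(3-t)$, which solves $\Box\phi^0=-2$, and we bend its lower zero set. Let $Z=\{1.9\leq t\leq3.2,\ r\leq6\}$. We say that $\alpha\in C^\infty([2,10])$ is \emph{$\kappa$-admissible} if
$$
\alpha(b)=4-b\ \text{ for }b\leq3.6,\qquad|\alpha(b)-(4-b)|\leq\kappa,\qquad-1-\kappa\leq\alpha'\leq0.
$$
For small $\kappa$, the set $\Sigma_\alpha=\{a=\alpha(b),\ r\leq6\}$ is a smooth graph over $B_6$, close to $t=2$, with $\varrho^2=-4\alpha'/(1-\alpha')^2$. Thus it is null wherever $\alpha'=0$.

\begin{lem}\label{slab}
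There is $\kappa\in(0,\frac1{10})$ such that, for each $\kappa$-admissible $\alpha$, the equation $\Box\phi=-2$ has a smooth solution $\phi=\phi_\alpha$ in $Z$ which vanishes on $\Sigma_\alpha$ and satisfies
\begin{equation}\label{slabest}
|\phi-\phi^0|+|\phi_a-\phi^0_a|\leq\frac1{100},\qquad-C\leq\phi_b\leq\phi^0_b+\frac1{100}.
\end{equation}
The map $\alpha\mapsto\phi_\alpha$ is tame, and the restriction of $\phi_\alpha$ to $\{b\leq b'\}$ depends only on the restriction of $\alpha$ to $[2,b']$.
\end{lem}

\begin{proof}
For $v=\sqrt r\,\phi$ the equation becomes
$$
v_{ab}=H(v):=\frac v{16r^2}-\frac{\sqrt r}2.
$$
Let $v^0=\sqrt r\,\phi^0$. On the rectangle $-7\leq a\leq3$, $3.5\leq b\leq10$, where $r\geq\frac14$, consider
$$
v(a,b)=\int_{\alpha(b)}^aP(a',b)\,da',\qquad P(a,b)=v^0_a(a,3.5)+\int_{3.5}^bH(v)(a,b')\,db'.
$$
This is a linear Volterra equation in $b$, so it has a unique continuous solution, with the stated domain of dependence. We have $v_a=P$ and
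\begin{equation}\label{vb}
v_b=-\alpha'(b)P(\alpha(b),b)+\int_{\alpha(b)}^aH(v)(a',b)\,da'.
\end{equation}
By induction, $v$ is smooth and depends tamely on $\alpha$. When $\alpha=4-b$ the solution is $v^0$. In particular $v=v^0$ for $b\leq3.6$ in every case, and we set $\phi=\phi^0$ for $b\leq3.5$.

Gronwall's lemma gives $|v-v^0|+|P-v^0_a|\leq C\kappa$. Hence $P(\alpha(b),b)>0$ for small $\kappa$, and by \eqref{vb}
$$
v_b-v^0_b=(-\alpha'-1)P(\alpha(b),b)+O(\kappa)\in[-C,C\kappa].
$$
This proves \eqref{slabest}.
\end{proof}

\noindent By \eqref{slabest} we have $\phi\leq0.26$ in $Z$, and
\begin{equation}\label{slabsign}
\begin{gathered}
\phi_a\geq\tfrac13\ \text{ for }t\leq2.1,\qquad\phi\geq\tfrac1{20}\ \text{ for }2.1\leq t\leq2.9,\\
\phi_a,\phi_b\leq-\tfrac13\ \text{ for }t\geq2.9.
\end{gathered}
\end{equation}
So $\phi_\alpha$ also vanishes on a uniformly spacelike interface $\Sigma'_\alpha$ over $B_6$, which lies in $|t-3|\leq\frac1{20}$.

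We fix a $\frac\kappa2$-admissible function $\alpha_0$ which vanishes on an interval $[b_0,b_1]$, with $4<b_0<b_1<4.1$, and has $\alpha_0'<0$ elsewhere. We also require $\alpha_0(b)=\exp(-(b_0-b)^{-1/2})$ in a left neighborhood of $b_0$, so that
\begin{equation}\label{flat}
|\alpha_0'|\geq c\,\alpha_0\log^3(10/\alpha_0)\quad\text{on }[2,b_0).
\end{equation}
Thus $\Sigma_{\alpha_0}$ contains a band of the light cone $a=0$. The configuration which will reproduce itself is the free wave
$$
\Psi=\cP\Big(\Sigma'_{\alpha_0},\,-\zeta(r-5)\sqrt{1+|d\phi_{\alpha_0}|^2}\Big).
$$
Set $h_*=\Psi(\cdot,0)$ and $T=3.1$. By \eqref{poisson},
\begin{equation}\label{Psineg}
\Psi\leq-c<0\quad\text{on }\{t\geq T,\ b\leq7.5\}.
\end{equation}

We now choose $\mu$. Let $\chi\in C_c^\infty(-2,8)$ equal $1$ on $[-1,7.5]$. Let $\xi$ be smooth, with $\xi=0$ on $(-\infty,7]$, $\xi'>0$ on $(7,9)$ and $\xi=1$ on $[9,\infty)$. Put $C_0=1+\|\chi h_*\|_{C^1}$ and
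$$
\nu=\sqrt\mu\,\xi'-2C_0\mu\,\mathbf 1_{[-2,8]}.
$$
If $\mu$ is small enough, then
\begin{gather}
\cI\nu\geq0\quad\text{on }\R,\label{mu1}\\
\int_a^b\nu(s)\Big(\frac{b-s}{s-a}\Big)^{\pm1/2}ds\geq0\quad\text{for }-1\leq a<b,\ b\geq20,\label{mu2}\\
\sqrt\mu\,\cM\xi\geq3C_0\mu\quad\text{for }a\geq-1,\ b\geq7.5.\label{mu3}
\end{gather}
Indeed, in \eqref{mu1} and \eqref{mu2} there is nothing to prove when the lower limit of integration exceeds $8$. Otherwise, the integral of the weight against $\mathbf 1_{[-2,8]}$ is at most an absolute constant times its integral against $\xi'$ over $[8.5,9]$. In \eqref{mu3}, the average \eqref{mean} gives a mass bounded from below to $[7.25,\infty)$. One more smallness condition on $\mu$ will appear in \eqref{mu4}.

\subsection{A nearly null interface}
We perturb the null band by an amount of order $\delta$. The perturbation is described by a function $p\in S^0_\delta$ on $\R$ such that
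\begin{equation}\label{pclass}
\begin{gathered}
p\geq\frac{\sqrt\mu}2,\qquad p\leq1\ \text{ on }[2,3],\qquad p=\sqrt\mu\ \text{ on }[3,\infty),\\
8\int_{-2\lambda}^5p^2\,dy\leq b_1^2-b_0^2.
\end{gathered}
\end{equation}
Let $A:(0,\infty)\to\R$ be the inverse of the decreasing function
$$
\Gamma(y)=\Big(b_0^2+8\int_y^5p^2\Big)^{1/2}.
$$
Fix $\chi_0\in C_c^\infty(3.7,4.3)$, with $\chi_0\geq0$ and $\chi_0=1$ on $[3.8,4.2]$, and define
\begin{equation}\label{defw}
\alpha=\alpha_0+\delta\chi_0A,\qquad w=\cP\Big(\Sigma_\alpha,\,\zeta(r-5)\sqrt{1+|d\phi_\alpha|^2}\Big).
\end{equation}
Then $\alpha-\alpha_0\in S^1_\delta$. Since $A'=-b/(4p(A)^2)$ and $\alpha_0'\leq-c$ off $[3.8,4.2]$, the function $\alpha$ is $\kappa$-admissible, with $-\alpha'\geq\delta^{1+o(1)}$. Hence $\Sigma_\alpha$ is an interface and $w$ is moderate. Moreover, for $\phi=\phi_\alpha$,
\begin{equation}\label{Qlow}
|d\phi|^2=-4\alpha'\phi_a^2\geq\delta^2\quad\text{on }\Sigma_\alpha.
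\end{equation}
Although $\phi_\alpha$ hardly depends on $p$, the wave $w$ does so at leading order near the origin.

\begin{lem}\label{lens}
There are functions $h_1\leq-2\sqrt\mu$ on $[-2,4]$, independent of $p$ and bounded in every $C^k$ uniformly in $n$, and a tame operation $\cN$, such that
\begin{equation}\label{axis}
w(\delta s,0)=h_1(s)-\cI(p-\sqrt\mu)(s)-\delta\cN(p)(s),\qquad-2\lambda\leq s\leq3.
\end{equation}
Furthermore, $w(\tau,0)\geq-C$ for all $\tau\geq2\delta$.
\end{lem}

\begin{proof}
Let $q$ be the normal derivative in \eqref{defw}, which is bounded. For $\tau\geq2$, formula \eqref{poisson} gives $w(\tau,0)\geq0$. For $-1\leq\tau<2$, we parametrize $\Sigma_\alpha$ by $a$. Since $dr^2-dt^2=-da\,db$, we get
\begin{equation}\label{axisint}
w(\tau,0)=-\int_\tau^2\frac{(b-a)\,q\,\sqrt{|db/da|}}{2\sqrt{(a-\tau)(b-\tau)}}\,da.
\end{equation}
By \eqref{pclass}, the part $-2\lambda\delta\leq a\leq5\delta$ of $\Sigma_\alpha$ is given by $a=\delta y$, $b=\Gamma(y)\in[b_0,b_1]$. On the part $a\geq5\delta$, that is $b\leq b_0$, neither $\alpha$ nor $q$ depends on $p$. There we have $\alpha_0\leq a\leq\alpha_0+C\delta$ and $|\alpha'|\geq c(|\alpha_0'|+\delta)$. With \eqref{flat} it follows that
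$$
\Big|\frac{db}{da}\Big|\leq\frac C\delta\,\mathbf 1_{\{a\leq C\delta\}}+\frac C{a\log^3(10/a)},\qquad2\delta\leq a\leq2.
$$
As $a^{-1}\log^{-3/2}(10/a)$ is integrable on $(0,2)$, the integral \eqref{axisint} is uniformly bounded for $\tau\geq2\delta$, as one sees by splitting it at $a=2\tau$.

Now let $\tau=\delta s$ and let $-R(s)$ be the contribution of $a\geq5\delta$. For $-2\leq s\leq4$ we have $a-\tau\geq a/5\geq\delta$ there. So the same estimate bounds $R\geq0$ and each of its derivatives. Since $-\Gamma\Gamma'=4p^2$, the remaining contribution is
$$
-\int_s^5\frac{p(y)}{\sqrt{y-s}}\;\frac{(\Gamma(y)-\delta y)\,q}{\sqrt{\Gamma(y)(\Gamma(y)-\delta s)}}\,dy,\qquad q^2=1+\delta\,\frac{\Gamma\phi_a^2}{p^2}.
$$
The second fraction has the form $1+\delta J(s,y)$, where $J$ depends tamely on $p$. We obtain \eqref{axis} with
$$
h_1(s)=-R(s)-2\sqrt{\mu(5-s)},\qquad\cN(p)(s)=\int_s^5\frac{p(y)J(s,y)}{\sqrt{y-s}}\,dy.
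$$
The substitution $y=s+(5-s)\vartheta^2$ shows that $\cN$ is tame.
\end{proof}

\subsection{The approximate solution}
One stage of the cascade takes place in the slightly enlarged truncated cone
$$
\cK=\{T\lambda\delta\leq t\leq T,\ r\leq t+\lambda\delta/2\}.
$$

\begin{prop}\label{approx}
For large $n$ there is a smooth function $U$ on $\cK$ with the following properties.
\begin{itemize}
\item[i)] $-D+c\leq U\leq\frac12$, $\|U\|_{C^k}\leq\eta^{-C_k}$, and $\Box U+f_n(U)\in S^\infty_\eta$.
\item[ii)] At $t=T\lambda\delta$, the Cauchy data of $U$ are those of $-D-\mu\Psi(\cdot/\lambda\delta)$. At $t=T$, they differ from those of $\Psi$ by an element of $S^1_\delta$.
\item[iii)] The set $\cK$ is cut into four consecutive parts by three disjoint layers. In each layer, one of the functions $s=U/\eta$, $s=(-2M-U)/\eta$ takes values in $[0,1]$, equals $0$ on one face and $1$ on the other, and satisfies $|dU|^2\geq G(s)+\eta$. Off the layers, $|f_n'(U)|\leq1+\delta^{-1}\mathbf 1_{\{t\leq\delta\}}$.
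\end{itemize}
\end{prop}

\begin{proof}
The term $e_n$ in \eqref{split} is an admissible error and will be ignored. In Steps 1 and 2 we use variables magnified by the factor $1/\delta$. In these variables the equation is $\Box W+\delta^2f_n(W)=0$, and we work in
$$
\Omega=\{T\lambda\leq t\leq1,\ a\geq-\lambda\}.
$$

\medskip
\noindent\emph{Step 1: the Moser profile.} Let
$$
\varphi(y)=\chi(y)\big(\mu h_*(y)+h_1(\lambda y)-h_1(0)\big),
$$
so that $|\varphi|,|\varphi'|\leq C_0\mu$ for large $n$. Define
$$
h_2(s)=-\varphi(s/\lambda)-\sqrt\mu\,\big(1-\xi(s/\lambda)\big)-\sigma\int_s^\infty\xi(y/\lambda)\zeta(y)\,\frac{dy}y,
$$
where $\sigma$ is determined by
$$
\sigma\int_0^\infty\xi(y/\lambda)\zeta(y)\,\frac{dy}y=D+h_1(0)-\sqrt\mu.
$$
By \eqref{par},
\begin{equation}\label{sigma}
\sigma>0,\qquad\sigma\log(1/\lambda)=D+O(1),\qquad\sigma^2\log(1/\lambda)\to0.
\end{equation}
Let $h_0=h_1+h_2$ on $[-1,3]$, extended by a cutoff to an element of $S^0_\delta$ on $\R$, and let $W_0=\cM h_0$. On $[-\lambda,3]$ we have $h_0\leq-\sqrt\mu$, because $C_0\mu\leq\sqrt\mu$ by \eqref{mu3}, and
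\begin{equation}\label{hlog}
h_0(s)=\sigma\log(s+2\lambda)+O(1).
\end{equation}
Moreover,
$$
h_0(s)+D=h_1(s)-h_1(0)-\varphi(s/\lambda)+\sqrt\mu\,\xi(s/\lambda)+\sigma\int_0^s\xi(y/\lambda)\zeta(y)\,\frac{dy}y.
$$
Thus $h_0+D\geq-\mu h_*(\cdot/\lambda)$ on $[-\lambda,7.5\lambda]$, with equality on $[-\lambda,7\lambda]$. In particular,
\begin{equation}\label{copy}
W_0=-D-\mu\Psi(\cdot/\lambda)\quad\text{for }a\geq-\lambda,\ b\leq7\lambda.
\end{equation}
We also have $h_0+D\geq\sqrt\mu\,\xi(\cdot/\lambda)-2C_0\mu$ on $[-\lambda,3]$. Indeed, $h_1(s)-h_1(0)=o(1)$ for $s\leq\sqrt\lambda$, while the integral term exceeds $D/3$ for $s\geq\sqrt\lambda$. We average these bounds by means of \eqref{mean}, using \eqref{Psineg} where $b\leq7.5\lambda$ and \eqref{mu3} where $b\geq7.5\lambda$. This yields
\begin{equation}\label{Wrange}
-D+c\leq W_0\leq-c,\qquad W_0=\sigma\log t+O(1)\quad\text{in }\Omega.
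\end{equation}

Define $t_1<t_2$ by $\sigma\log t_1=-\frac94M$ and $\sigma\log t_2=-\frac74M$. By \eqref{par} and \eqref{sigma}, $t_1\geq20\lambda$ and $t_2=o(\sigma)$. Since $h_1'$ is bounded, we get
$$
h_0'(s)\geq1+\lambda^{-1}\nu(s/\lambda),\qquad-\lambda\leq s\leq3t_2.
$$
Hence \eqref{meander} and \eqref{mu2} give
\begin{equation}\label{Wmono}
\partial_aW_0\geq c,\quad\partial_bW_0\geq c\qquad\text{in }\Omega\cap\{t_1\leq t\leq t_2\}.
\end{equation}
Properties \eqref{Wrange} and \eqref{Wmono} are inherited by every element of $W_0+S^2_\delta$.

\medskip
\noindent\emph{Step 2: the nonlinear terms in $\Omega$.} Let $W^-$ solve
$$
\Box W^--2\delta^2\zeta(-2M-W^-)=0,
$$
with the Cauchy data of $W_0$ at $t=T\lambda$. By \eqref{split}, this is the right equation as long as $W^-\leq-2M-\eta$, and $W^-\in W_0+S^2_\delta$ by \eqref{weak}. In view of \eqref{Wrange} and \eqref{Wmono}, the set $\{W^-=-2M\}\cap\Omega$ is an interface between the times $t_1$ and $t_2$. Its rim lies on $a=-\lambda$, and $1/\varrho\in S^0_\delta$. Its part in $a\geq-\lambda/2$ stays at radial distance at least $\lambda/4$ from the rim.

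Apply Lemma \ref{layer} (down) to $u^-=-2M-W^-(\cdot/\delta)$. In magnified variables, the jump of $|dW|^2$ is $\delta^2$ up to a negligible error. So the Cauchy data required above the layer differ from those of $W_0$ by an element of $S^2_\delta$. Cutting this difference off within distance $\lambda/8$ of the rim, we obtain a free wave $W^\circ\in W_0+S^2_\delta$. The lemma joins $W^-$ to $W^\circ$ across a layer which cuts through $\Omega\cap\{a\geq-\lambda/2\}$. Above the layer and for $t\leq t_2$ we have $-2M\leq W^\circ<-\frac32M$, a range in which the nonlinearity vanishes.

For $t\geq t_2$ we continue with the solution $W^+$ of $\Box W^++\delta^2\tilde g_n(W^+)=0$ which has the Cauchy data of $W^\circ$ at $t_2$. Again $W^+\in W_0+S^2_\delta$. By \eqref{Wrange}, we have $-2M<W^+<0$ in $\Omega\cap\{t\geq t_2\}$, so this is the right equation. Near $t=1$ we have $-C\leq W^+<0$, and the nonlinearity vanishes. Let $\tilde W$ be the free wave with the Cauchy data of $W^+$ at $t=1$. Then
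$$
\tilde h:=\tilde W(\cdot,0)\in h_0+S^2_\delta.
$$
After scaling back, we have defined $U$ in $\cK\cap\{t\leq\delta\}$, and the first assertion of ii) follows from \eqref{copy}.

\medskip
\noindent\emph{Step 3: the choice of the interface.} Set $p_0=\sqrt\mu+\frac1\pi\cI h_2'$. By \eqref{abel}, $h_1-\cI(p_0-\sqrt\mu)=h_0$ on $[-1,3]$. Clearly $p_0=\sqrt\mu$ on $[1,\infty)$. Since $h_2'\geq\lambda^{-1}\nu(\cdot/\lambda)$, \eqref{mu1} gives $p_0\geq\sqrt\mu$ on $\R$. For $y\geq-2\lambda$,
$$
p_0(y)\leq\sqrt\mu+C\sqrt{\mu/\lambda}\;\mathbf 1_{\{y\leq9\lambda\}}+\frac{C\sigma}{\sqrt{y+3\lambda}},
$$
with $C$ independent of $\mu$. Therefore, by \eqref{sigma},
\begin{equation}\label{mu4}
8\int_{-2\lambda}^5p_0^2\,dy\leq C\mu+o(1)\leq\frac12(b_1^2-b_0^2),
\end{equation}
provided that $\mu$ is small. This is our last requirement on $\mu$. Thus \eqref{pclass} holds for every $p\in p_0+S^1_\delta$ which equals $\sqrt\mu$ on $[3,\infty)$.

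Let $\chi_1\in S^0_\delta$ be supported in $(-2\lambda,3)$ and equal to $1$ on $[-\lambda,\frac52]$. By Lemma \ref{iter} we can solve
$$
p=p_0-\frac1\pi\cI\Big(\big[\chi_1\big(h_0-\tilde h-\delta\cN(p)\big)\big]'\Big)
$$
modulo $S^\infty_\delta$; note that all the iterates equal $\sqrt\mu$ on $[3,\infty)$. Applying $\cI$ and using \eqref{axis}, we find that $w(\delta s,0)-\tilde h(s)$ is negligible on $[-\lambda,\frac52]$. By \eqref{mean}, we can add a negligible free wave to $w$ and obtain a free wave $\tilde w$ with $\tilde w(\delta s,0)=\tilde h(s)$ on $[-\frac\lambda2,\frac94]$. Then $\tilde w=\tilde W(\cdot/\delta)$ near $\cK\cap\{t=\delta\}$ in $\cK$, and we continue $U$ by $\tilde w$.

\medskip
\noindent\emph{Step 4: up and down the step.} On $\Sigma_\alpha\cap\{r\leq5\}$ we have $w_t\geq1$. So $\tilde w$ vanishes on an interface $\tilde\Sigma$ over $B_5$ which is a negligible perturbation of $\Sigma_\alpha$. By \eqref{Qlow}, $|d\tilde w|^2-1\geq\delta^2/2$ there.

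Consider the points of $\cK$ which lie below $\tilde\Sigma$ and have $t\geq\delta$. Their future light cones meet $\tilde\Sigma$ inside $\cK$, so \eqref{poisson} gives $\tilde w<0$ at these points. On the other hand, by \eqref{hlog} and Lemma \ref{lens},
$$
\tilde w(\tau,0)\geq\sigma\log\min\{1,\tau/\delta+2\lambda\}-C,\qquad-\lambda\delta/2\leq\tau\leq7.
$$
Hence $\tilde w\geq-C$ at the same points, by \eqref{mean}. So the nonlinearity vanishes there, as it should.

Apply Lemma \ref{layer} (up) to $\tilde w$. By the definition \eqref{defw} of $w$, the Cauchy data required above the layer differ negligibly from those of $\phi_\alpha$. Over $B_4$ they are therefore attained by a function $\tilde\phi$ which is the sum of $\phi_\alpha$ and a negligible free wave. We continue $U$ through the layer and then by $\tilde\phi$.

Next apply Lemma \ref{layer} (down) to $\tilde\phi$, at its zero set near $\Sigma'_\alpha$. By \eqref{slabest} and \eqref{slabsign}, we have $\eta\leq\tilde\phi\leq\frac12$ between the two layers in $\cK$. Hence $g_n(\tilde\phi)=2$ and the equation holds there. Above the last layer we take
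$$
\tilde\Psi=\cP\Big(\{t=\Theta_1\},\,-\zeta(r-5)\sqrt{1+Q_1}\Big),
$$
with $\Theta_1,Q_1$ given by the lemma. Since $\alpha-\alpha_0\in S^1_\delta$ and $\Sigma'_\alpha$ is uniformly spacelike, tameness gives $\tilde\Psi-\Psi\in S^1_\delta$. By \eqref{poisson}, $-C\leq\tilde\Psi\leq0$ above the layer, and the equation holds once more. This completes ii). Properties i) and iii) follow from \eqref{inlayer}, \eqref{split} and the ranges of $U$ found in each region.
\end{proof}

\section{The cascade: proof of Theorem \ref{main}}\label{SecCascade}

\subsection{Stability with a polynomial loss}
Since $f_n'$ is of size at least $\eta^{-2}$, a direct use of Gronwall's lemma would amplify errors too much. The timelike gradient of $U$ in the layers gives a far better estimate. We write $\|\cdot\|_{(k)}$ for the norm of Cauchy data in $H^{k+1}\times H^k$.

\begin{lem}\label{linear}
Let $V$ be supported in $\cK$, with $|V|\leq|f_n'(U)|+1$. Let $z$ be smooth and compactly supported in $[T\lambda\delta,t']\times\R^2$, $t'\leq T$, and let $\Box z+Vz=g$. Then
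$$
\sup_t\|z(t)\|_{(0)}\leq\eta^{-C}\Big(\|z(T\lambda\delta)\|_{(0)}+\sup_t\|g(t)\|_{L^2}\Big).
$$
\end{lem}

\begin{proof}
Distinguishing between $\zeta\geq1/e$ and $\zeta<1/e$, we see that $|G^{(j)}|\leq CL^j(G+\eta)$ for $j=1,2$. In each layer, let $\tau$ be the one of the functions $s$, $1-s$ which increases with $t$, and put
$$
m=C_1L\,\eta^{-1}\sqrt{G(s)+\eta}\geq1,\qquad\Lambda=C_2L.
$$
For suitable constants $C_1,C_2$, Proposition \ref{approx} iii) gives
\begin{equation}\label{mcond}
|V|\leq m^2,\qquad|m_t|\leq\Lambda m\tau_t,\qquad m\leq\Lambda|d\tau|.
\end{equation}
Off the layers set $m=1$, and let $\bar m=\sup m$.

We define a weight $\omega$, equal to $1$ outside $\cK$ and below the first layer. If $\omega_i$ is its value just below the $i$-th layer, we set $\omega=\omega_i\bar m^{-2}e^{-4\Lambda\tau}$ in that layer, and $\omega=\omega_i\bar m^{-2}e^{-4\Lambda}$ in the next part of $\cK$. Then $\eta^C\leq\omega\leq\omega m^2\leq1$. Consider
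$$
\mathcal E(t)=\frac12\int_{\R^2}\omega\,\big(z_t^2+|\nabla z|^2+m^2z^2\big)\,dx.
$$
The functions $\omega$ and $\omega m^2$ jump only across spacelike or null surfaces, and only downwards as $t$ increases. So the jumps contribute nonpositive flux terms to the energy identity.

In a layer, the integrand of $\mathcal E'$ is $\omega$ times
$$
-4\Lambda\Big[\frac{\tau_t}2\big(z_t^2+|\nabla z|^2+m^2z^2\big)-z_t\nabla\tau\cdot\nabla z\Big]+mm_tz^2+(m^2-V)zz_t+gz_t.
$$
The bracket is at least $Y/2$, where $Y=|d\tau|^2z_t^2/\tau_t+\tau_tm^2z^2$. By \eqref{mcond}, each of the next two terms is at most $\Lambda Y$. Hence the whole expression is at most $gz_t$. Using the bound on $V$ off the layers, we arrive at
$$
\mathcal E'\leq\big(3+\delta^{-1}\mathbf 1_{\{t\leq\delta\}}\big)\mathcal E+\|g\|_{L^2}\sqrt{2\mathcal E}.
$$
The coefficient of $\mathcal E$ has a bounded integral, and the claim follows.
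\end{proof}

\begin{prop}\label{stage}
There is $n_1$ with the following property. Let $n\geq n_1$, and let $X$ be smooth radial Cauchy data on $B_T$ with $\|X\|_{(1)}\leq\delta_{n+1}^{1/2}$. Let $\Psi_X$ denote a function whose Cauchy data on $\{T\}\times B_T$ are those of $\Psi$ plus $X$. Then there is a smooth solution $\hat U$ of $\Box\hat U+f_n(\hat U)=0$ in $\{T\lambda\delta\leq t\leq T,\ r\leq t\}$, with $-D<\hat U<1$, which has the Cauchy data of $-D-\mu\Psi_X(\cdot/\lambda\delta)$ at $t=T\lambda\delta$, and those of $\Psi_{X'}$ at $t=T$ for some $X'$. Moreover:
\begin{itemize}
\item[i)] for every $k\geq1$ there is $n_k$, equal to $n_1$ when $k=1$, such that $n\geq n_k$ and $\|X\|_{(k)}\leq\delta_{n+1}^{1/2}$ imply $\|X'\|_{(k)}\leq\delta_n^{1/2}$;
\item[ii)] for all fixed $n\geq n_1$ and $k\geq1$, the norms $\|X'\|_{(k)}$ and $\|\hat U\|_{C^{k-1}}$ are bounded in terms of $\|X\|_{(k)}$.
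\end{itemize}
\end{prop}

\begin{proof}
We extend $X$ to $\R^2$ by a linear operator which preserves radial symmetry, is bounded in every $H^k$, and produces compactly supported functions. Let $\mathcal R=\Box U+f_n(U)$ and $\theta=\zeta\big(2(r-t)/\lambda\delta\big)$. In $[T\lambda\delta,T]\times\R^2$ we solve
$$
\Box z+\theta\big(f_n(U+z)-f_n(U)\big)=-\theta\mathcal R,
$$
taking as initial data $-\mu X$, rescaled by the factor $\lambda\delta$. As $f_n$ and its derivatives are bounded, $z$ exists and is smooth on the whole interval.

The nonlinear term equals $Vz$, with $V=\theta\int_0^1f_n'(U+\vartheta z)\,d\vartheta$. Since $\|f_n''\|_\infty\leq C(L/\eta)^3$, Lemma \ref{linear} applies as long as $|z|\leq\eta^4$. Under the same condition, the Gagliardo--Nirenberg inequalities give
$$
\big\|\theta\big(f_n(U+z)-f_n(U)\big)\big\|_{H^j}\leq\eta^{-C_j}\|z\|_{H^j}.
$$
Starting from Lemma \ref{linear}, and applying the energy inequality for $\Box$ successively with $j=1,\dots,k$, we obtain
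\begin{equation}\label{zest}
\sup_t\|z(t)\|_{(k)}\leq\eta^{-C_k}\big(\|X\|_{(k)}+\|\mathcal R\|_{C^k}\big).
\end{equation}
Now $\delta_{n+1}^{1/2}=\eta^{n+1}$ and $\mathcal R\in S^\infty_\eta$. If $n_1$ is large, \eqref{zest} with $k=1$ and the embedding $H^2\subset L^\infty$ give $|z|\leq\eta^5$. By continuity, the condition $|z|\leq\eta^4$ holds up to $t=T$, and so does \eqref{zest} for every $k$.

Since $\theta=1$ for $r\leq t$, the function $\hat U=U+z$ is the required solution. Assertions i) and ii) follow from \eqref{zest} and Proposition \ref{approx} ii), higher time derivatives being given by the equation.
\end{proof}

\subsection{A singular solution in the cone}
For $N>n_1$, set $X^N_N=0$. Going down from $n=N-1$ to $n=n_1$, apply Proposition \ref{stage} to $X=X^N_{n+1}$, and call $\hat U^N_n$ and $X^N_n$ the resulting $\hat U$ and $X'$. This is allowed by i) with $k=1$. As in \eqref{scale}, put
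$$
u^N=(-1)^n\big(c_n+\mu^n\hat U^N_n(\cdot/\ell_n)\big)\quad\text{for }T\ell_{n+1}\leq t\leq T\ell_n,\ r\leq t.
$$
We have $\ell_{n+1}=\lambda\delta\ell_n$ and
$$
c_n+\mu^n(-D-\mu\Psi_X)=-\big(c_{n+1}+\mu^{n+1}\Psi_X\big),
$$
so consecutive pieces have the same Cauchy data. Thus $u^N$ is a smooth solution of $\Box u+f(u)=0$ in $\{T\ell_N\leq t\leq T\ell_{n_1},\ r\leq t\}$.

Fix $k$. By i), $\|X^N_n\|_{(k)}\leq\delta_n^{1/2}$ for $n_k\leq n\leq N$. By ii), the finitely many norms with $n<n_k$ are bounded independently of $N$. Hence, for every $n$, the functions $\hat U^N_n$ are bounded in every $C^k$ as $N\to\infty$. A subsequence of $u^N$ converges to a radial solution $\bar u$, smooth in $\{0<t\leq T\ell_{n_1},\ r\leq t\}$ up to the boundary. Its Cauchy data at $t=T\ell_n$ are those of
\begin{equation}\label{limitdata}
(-1)^n\big(c_n+\mu^n\Psi_{X_n}(\cdot/\ell_n)\big),\qquad\text{with }\|X_n\|_{(1)}\leq\delta_n^{1/2}.
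\end{equation}
In particular $\bar u(T\ell_n,0)=(-1)^nc_n+o(1)$, and $c_n\to\infty$.

\subsection{Data of small energy}
Take a large even $n$ and set $t_*=T\ell_n$. Extend $X_n$ as above, add the Cauchy data of $\Psi$ at time $T$, and multiply by a nonnegative radial cutoff which equals $1$ on $B_T$ and is supported in $B_4$. We obtain a smooth pair $(Y_0,Y_1)$, bounded in $H^2\times H^1$ uniformly in $n$, and $Y_0\leq0$ by \eqref{Psineg}. Define
$$
u_0(x)=c_n\,\zeta\Big(\frac{2\log(r/\ell_n)}{\log(1/\ell_n)}\Big)+\mu^nY_0\Big(\frac x{\ell_n}\Big),\qquad u_1(x)=-\frac{\mu^n}{\ell_n}\,Y_1\Big(\frac x{\ell_n}\Big).
$$
These functions are smooth and supported in $r\leq\sqrt{\ell_n}$, and $0\leq u_0\leq c_n$. By \eqref{deff}, $F(c_n)\leq C\ell_{n-1}^{-2}$. Therefore, by \eqref{par} and the definition of $\ell_n$,
$$
E\leq C\Big(\frac{c_n^2}{\log(1/\ell_n)}+\mu^{2n}+\frac{\ell_n}{\ell_{n-1}^2}\Big)\longrightarrow0\quad\text{as }n\to\infty.
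$$

Let $u$ be the solution of \eqref{NLW} with these data. It remains smooth as long as it remains bounded, see e.g.\ \cite{ShS}. By \eqref{limitdata} and finite speed of propagation, $u(t,x)=\bar u(t_*-t,x)$ for $r\leq t_*-t$, and $u$ vanishes for $r\geq1$, $t\leq t_*$. Moreover, the radial version of \eqref{ZM}, which is just the Cauchy--Schwarz inequality, gives
$$
|u(t,x)|^2\leq\frac E\pi\log\frac1r,\qquad0<r\leq1.
$$
Hence $u$ is bounded, and thus smooth, on $[0,t']\times\R^2$ for every $t'<t_*$. Finally,
$$
u(t_*-T\ell_j,0)=(-1)^jc_j+o(1)\quad\text{as }j\to\infty,
$$
and the proof of Theorem \ref{main} is complete.

\section{The critical exponent: proof of Theorem \ref{crit}}

The function $f$ of Theorem \ref{main} belongs to $\mathcal F_\gamma$ for every $\gamma>2$, so that i) implies ii). For completeness we recall the converse. Let $f$ satisfy \eqref{sign} and $|f(s)|\leq Ce^{\beta s^2}$, and let $u$ be a smooth solution with compactly supported data and $\beta E<\pi$. Choose $m>2$ with $2m\beta E\leq4\pi$. Since $\|\nabla u(t)\|_2^2\leq2E$, inequality \eqref{Mi} bounds $f(u(t))$ in $L^m(\R^2)$ on bounded time intervals. The conjugate exponent $m'$ is less than $2$, so the fundamental solution of $\Box$ at time $t$ has norm $Ct^{2/m'-1}$ in $L^{m'}(\R^2)$. By Duhamel's formula, $u$ is bounded on bounded time intervals, and hence global. If $\gamma<2$, then $\beta$ can be taken arbitrarily small, and every energy is allowed.

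\section{Final remarks}

\begin{rem}
By \eqref{deff} and Stirling's formula, our nonlinearity satisfies
$$
\frac{\log F(s)}{s^2}\to\infty,\qquad\log f(s)\leq s^2\exp\Big(\frac{C\log s}{\log\log s}\Big)\qquad\text{as }s\to+\infty.
$$
We do not know whether the last factor can be replaced by any prescribed function tending to infinity.
\end{rem}

\begin{rem}
The change of sign at each stage cannot be avoided. The fundamental solution in the plane is nonnegative. So, under \eqref{sign}, a solution which is bounded from below on a bounded time interval is also bounded from above there, and conversely.
\end{rem}

\begin{rem}
The function \eqref{deff} is far from monotone. The proof uses this in an essential way: just above a steep step, $F$ must be almost flat, so that the solution can stay there while it stores energy. Thus Theorem \ref{main} does not decide the case of monotone nonlinearities such as $s^3e^{s^4}$. It shows that a proof of global regularity for them has to use more than the sign of $f$, a bound on its growth and the smallness of the energy.
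\end{rem}

\end{document}
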